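\documentclass[reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm,hyperref}
\usepackage{fullpage}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\E}{\mathbb E}
\newcommand{\PP}{\mathbb P}
\newcommand{\V}{\mathbb V}
\newcommand{\cB}{\mathcal B}
\newcommand{\cD}{\mathcal D}
\newcommand{\cG}{\mathcal G}
\newcommand{\cH}{\mathcal H}
\newcommand{\cT}{\mathcal T}
\newcommand{\cY}{\mathcal Y}
\newcommand{\fh}{\mathfrak h}
\newcommand{\e}{\varepsilon}
\newcommand{\La}{\Lambda}
\newcommand{\p}{\partial}
\newcommand{\br}[1]{\langle #1\rangle}
\newcommand{\fl}[1]{\lfloor #1\rfloor}
\DeclareMathOperator{\cov}{Cov}
\DeclareMathOperator{\var}{Var}
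\DeclareMathOperator{\Hess}{Hess}

\begin{document}
\title{Discrete Gaussians and the Gaussian free field for non-integrable height functions}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study random functions $\Z^2\to\Z^m$ with an arbitrary uniformly convex gradient interaction at high temperature. The domain is any Lipschitz domain, possibly with holes, the boundary values are arbitrary Lipschitz data, and a weight of $q^{\mathrm{vol}}$ type is allowed. We prove that the surface tension is $C^2$ and that the fluctuations around the curved limit shape converge to the inhomogeneous Gaussian free field defined by its Hessian. When the heights of the holes are free, they are asymptotically discrete Gaussian and contribute an independent harmonic term. This establishes the analogues of the Kenyon--Okounkov conjecture and of Gorin's conjecture on holes for a class of models with no exact solvability.
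\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

\subsection{Background}
The height function of a random lozenge tiling of a large domain concentrates around a limit shape, which minimizes a surface tension functional~\cite{CKP}. Two conjectures describe the next order. Kenyon and Okounkov~\cite{KO} predicted that the fluctuations form a Gaussian free field in a geometry determined by the limit shape. For domains with holes, Gorin~\cite[Conjectures 24.1, 24.2]{Gor} predicted an additional component: the heights of the holes should be \emph{discrete Gaussian}, with a quadratic form given by a Dirichlet energy.

Ahn, Russkikh and Van Peski~\cite{ARV} verified both predictions for $q^{\mathrm{vol}}$ tilings of a cylinder. A hexagon with a hole of fixed height had been treated in~\cite{BuG}. Discrete Gaussian components have since been found for periodic Aztec diamonds~\cite{BN}, Temperleyan cylinders~\cite{CD} and gluings of trapezoids~\cite{BGG}, and Huang~\cite{Hua} proved the Kenyon--Okounkov conjecture for a general class of simply connected polygons.

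The heuristic behind both conjectures is a second order expansion of the surface tension functional~\cite[Lectures 12, 24]{Gor}. It uses nothing specific to lozenges, and the same picture is expected for rough height functions in general; see~\cite{Giu,GBDJ} for interacting dimers and the six-vertex model. The proofs, in contrast, rest on exact structure such as Schur functions, Kasteleyn matrices or loop equations.

Without such structure, convergence of an integer-valued height function to the Gaussian free field is known in several situations with a flat limit shape. These include the integer-valued Gaussian model at high temperature~\cite{BPR} and, in a recent preprint, throughout its rough phase~\cite{OA1}, weighted Lipschitz functions with zero boundary values~\cite{OA2}, and weakly interacting dimers in the plane~\cite{GMT}; see also~\cite{LL} for tilted low temperature interfaces. For real-valued convex models, where there is no discrete component, see~\cite{NS,GOS,Mil} for the central limit theorem and~\cite{AW,AD} for the $C^2$ regularity of the surface tension. We know of no earlier result on fluctuations around a curved limit shape, or on heights of holes, for an integer-valued model with local interactions and no exact structure. In this paper we prove both predictions for a large class of such models.

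\subsection{Height functions on domains with holes}\label{sec:model}
Fix $m\ge1$. For $h:\Z^2\to\R^m$ put $\nabla h(x)=(h(x+e_1)-h(x),\,h(x+e_2)-h(x))\in\R^{m\times2}$. Let $W:\R^{m\times2}\to\R$ be a $C^3$ function with bounded third derivatives such that
\begin{equation}\label{eq:W}
\lambda\beta\le\Hess W\le\beta
\end{equation}
for some $\lambda\in(0,1]$ and $\beta>0$. The parameter $\beta$ plays the role of inverse temperature. For finite $\La\subset\Z^2$, let $\La^*$ be the set of $x$ such that the triangle $\{x,x+e_1,x+e_2\}$ meets $\La$, and set
\[
H(h)=\sum_{x\in\La^*}W(\nabla h(x)).
\]

Let $\Omega\subset\R^2$ be a bounded Lipschitz domain. Its complement has an unbounded component $\Gamma_0$ and holes $\Gamma_1,\dots,\Gamma_\nu$, with $\nu\ge0$. Take $\La=N\Omega\cap\Z^2$. Let $b_N:\Z^2\to\Z^m$ have uniformly bounded gradients, and suppose that $N^{-1}b_N(\fl{N\,\cdot})$ converges locally uniformly to a function $\mathfrak b$. A \emph{height function} is a map $h:\Z^2\to\Z^m$ with
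\[
h=b_N\ \text{ on }N\Gamma_0,\qquad h=b_N+k_i\ \text{ on }N\Gamma_i\quad(1\le i\le\nu)
\]
for some $k=(k_1,\dots,k_\nu)\in\Z^{m\nu}$. Write $\br{h,\theta}=N^{-2}\sum_x h(x)\cdot\theta(x/N)$. Given $\rho\in C_c^\infty(\R^2;\R^m)$, we consider the measure
\begin{equation}\label{eq:measure}
\PP(h)=Z_N(\rho)^{-1}\exp\big(-H(h)+N\br{h,\rho}\big).
\end{equation}
If $m=1$ and $\rho$ equals a constant $c$ outside $\Gamma_0$, the last term is the weight $q^{\mathrm{vol}}$ with $q=e^{c/N}$.

As in~\cite{ARV} there are two versions. In the \emph{unrestricted} model $k$ is random, and we let $\V$ be the space of $v\in H^1(\R^2;\R^m)$ which vanish on $\Gamma_0$ and are constant on each hole. In the \emph{conditioned} model we impose $k=0$ and let $\V=H^1_0(\Omega;\R^m)$.

\subsection{Main results}
There is $\beta_0=\beta_0(\lambda,m)>0$ such that the three theorems below hold whenever $\beta\le\beta_0$. In particular $\beta_0$ does not depend on $\Omega$, on the boundary data or on $\rho$.

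\begin{definition}
Let $Z_R(p)$ be the sum of $e^{-H}$ over $\Z^m$-valued functions on $\{1,\dots,R-1\}^2$ with boundary values $\fl{px}$. The \emph{surface tension} is $\sigma(p)=-\lim_{R\to\infty}R^{-2}\log Z_R(p)$, for $p\in\R^{m\times 2}$.
\end{definition}

\begin{theorem}\label{thm:shape}
The function $\sigma$ is $C^2$, and its Hessian is bounded above and below by positive constants. In either model, let $\fh$ be the unique minimizer of
\[
\int_\Omega\sigma(\nabla v)-\int\rho\cdot v,\qquad v\in\mathfrak b+\V.
\]
Then $N^{-1}\br{h,\theta}\to\int\fh\cdot\theta$ in probability for every $\theta\in C_c^\infty(\R^2;\R^m)$.
\end{theorem}

The fluctuations are governed by the quadratic form
\begin{equation}\label{eq:form}
\cD(v)=\int_\Omega\Hess\sigma(\nabla\fh)\,(\nabla v,\nabla v).
\end{equation}
Let $\Phi$ be the Gaussian free field of $\cD$ with zero boundary conditions, see Definition~\ref{def:gff}.

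\begin{theorem}\label{thm:fixed}
In the conditioned model, $h-\E h$ converges to $\Phi$. That is, for any $\theta_1,\dots,\theta_r\in C_c^\infty(\Omega;\R^m)$, the vector $(\br{h-\E h,\theta_j})_{j\le r}$ converges in distribution to $(\Phi(\theta_j))_{j\le r}$.
\end{theorem}

For $a\in\R^{m\nu}$ let $g_a$ be the minimizer of $\cD$ among functions equal to $0$ on $\Gamma_0$ and to $a_i$ on $\Gamma_i$. It depends linearly on $a$.

\begin{definition}
The \emph{discrete Gaussian} with center $\mu\in\R^{m\nu}$ is the random vector $S\in\Z^{m\nu}$ with
\[
\PP(S=a)\propto\exp\big(-\tfrac12\cD(g_{a-\mu})\big).
\]
\end{definition}

\begin{theorem}\label{thm:free}
In the unrestricted model there are $\mu_N\in\R^{m\nu}$ with the following property. Along any subsequence on which $\mu_N-\fl{\mu_N}$ tends to a limit $\mu$,
\[
\big(k-\fl{\mu_N},\ h-\E h\big)\longrightarrow\big(S,\ \Phi+g_{S-\E S}\big)
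\]
in the sense of Theorem~\ref{thm:fixed}. Here $S$ is the discrete Gaussian with center $\mu$, and it is independent of $\Phi$.
\end{theorem}

\begin{remark}
The potential need not be even, close to quadratic, or a sum over edges, and no correlation inequality or reflection positivity is assumed. The case $m\ge2$ describes surfaces of higher codimension.

On the other hand, \eqref{eq:W} excludes hard constraints, and with them frozen regions. Our theorems therefore do not settle the conjectures for lozenge tilings themselves. We also do not identify $\mu_N$, which depends on microscopic details of the boundary data.
\end{remark}

\subsection{Methods}
The proof has two independent parts.

The first removes the integrality. We show that the Laplace transform of $h$ agrees, up to a factor $1+o(1)$, with that of a uniformly convex \emph{real-valued} model, in which the heights of the holes are real variables too. We convolve the measure with Gaussians of rapidly growing variance. At each step we split the effective potential into a part invariant under real shifts and a small periodic remainder. In two dimensions the field near a point can be shifted at bounded cost on each of logarithmically many annuli. These shifts are nearly independent, and together they average the remainder out.

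Gaussian smoothing of an integer-valued field is the starting point of~\cite{BPR}, the behavior of convexity under Gaussian convolution is surveyed in~\cite{BBD}, and shifts on many scales go back to Fr\"ohlich and Spencer~\cite{FS}. Since our reference measure is not Gaussian, we use convexity estimates in place of polymer expansions and complex translations.

The second part shows that in the real-valued model the variance of a linear statistic is an asymptotically equicontinuous function of the macroscopic weight $\rho$. The variational principle can then be differentiated twice. This gives at once the Gaussian limit, its covariance, and the regularity of $\sigma$. As in~\cite{AW}, we exploit a quantity which is monotone in the scale. We need no information about infinite volume Gibbs measures or about the regularity of $\fh$. The discrete Gaussian arises by restricting a log-concave, asymptotically Gaussian density to the lattice.

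\subsection{Organization}
Section~\ref{sec:prelim} defines the limiting field and collects standard estimates. Section~\ref{sec:real} constructs the real-valued model, and Section~\ref{sec:asym} studies its variances. The main theorems are proved in Section~\ref{sec:proofs}. In Section~\ref{sec:match} we compare them with the conjectures for tilings.

\section{Gaussian free field and preliminary estimates}\label{sec:prelim}

\subsection{Gaussian free field}
\begin{definition}\label{def:gff}
The Gaussian free field $\Phi$ of $\cD$ is the centered Gaussian family $\Phi(\theta)$, linear in $\theta$, with
\[
\var\Phi(\theta)=\cG_0(\theta):=\sup_{v\in H_0^1(\Omega;\R^m)}\Big(2\int\theta\cdot v-\cD(v)\Big).
\]
\end{definition}
Its covariance kernel is thus the Dirichlet Green's function of $-\operatorname{div}(\Hess\sigma(\nabla\fh)\nabla\,\cdot\,)$. Let $\cG(\theta)$ be the same supremum taken over $\V$. The functions $g_a$ are $\cD$-orthogonal to $H^1_0$. Hence in the unrestricted model $\cG(\theta)$ is the variance of $\Phi(\theta)+\int\theta\cdot g_a$, where $a\in\R^{m\nu}$ is independent of $\Phi$ and has density proportional to $\exp(-\frac12\cD(g_a))$.

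\subsection{Lattice functions}
Distances in $\Z^2$ are graph distances, and $\br x=1+|x|$. Let $\p$ be the set of vertices outside $\La$ of the triangles indexed by $\La^*$. For $x\in\La$ let $y_x\in\p$ be a nearest site outside $\La$, and let $d(x)=|x-y_x|$. For a function $u$ on $\La\cup\p$ we set $\nabla u=0$ off $\La^*$ and $D(u)=\sum_x|\nabla u(x)|^2$. Let $\cT_0=(\R^m)^\La$ be the space of functions vanishing outside $\La$, with its $\ell^2$ norm $|\cdot|$.

\begin{lemma}\label{lem:approx}
Let $w\in\cT_0$. The following hold with $C$ depending only on $\Omega$ and $m$.
\begin{enumerate}
\item[(a)] For each integer $1\le R\le N$ there is $w'\in\cT_0$, bilinear on each square of the grid $R\Z^2$, with $D(w')+R^{-2}|w-w'|^2\le CD(w)$.
\item[(b)] For each $\kappa>0$ there is $w_\kappa\in\cT_0$ with $\|\nabla w_\kappa\|_\infty\le C\kappa$ and
$\|\nabla(w-w_\kappa)\|_1\le C\sum_x|\nabla w(x)|\,\mathbf 1_{|\nabla w(x)|>\kappa}$.
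\end{enumerate}
\end{lemma}
\begin{proof}
Since $\Omega$ is Lipschitz, a ball of radius $r=O(N)$ centered outside $\La$ contains at least $cr^2$ sites outside $\La$. On such balls the Poincar\'e inequality holds for $w$ without subtracting the mean.

For (a), give $w'$ the value $0$ at grid points within distance $4R$ of $\La^c$, and the average of $w$ over the ball of radius $R$ at the other grid points. Then apply the Poincar\'e inequality around each square.

Part (b) is the Lipschitz truncation of~\cite{AF}. The set $B$ where the maximal function of $|\nabla w|$ exceeds $2\kappa$ has at most $C\kappa^{-1}\sum|\nabla w|\mathbf 1_{|\nabla w|>\kappa}$ points. For $x\notin B$, the $\ell^1$ Poincar\'e inequality on dyadic balls shows that $w(x)$ is within $C\kappa r$ of the average of $w$ over the ball of radius $r$ about $x$. Hence $w$ is $C\kappa$-Lipschitz on $B^c\cup\La^c$. Let $w_\kappa$ be a Lipschitz extension from this set.
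\end{proof}

\subsection{Convexity and decay of correlations}\label{sec:tools}
We use four standard facts. Below, $\p_y$ is the derivative in the variable $\varphi_y\in\R^m$, and $\p_v$ is the derivative in the direction $v$.

\emph{Convexity}~\cite{BL}. Consider a probability measure proportional to $e^{-E}$, where $\Hess E\ge q$ for a positive definite quadratic form $q$. Then
\begin{equation}\label{eq:BL}
\var F\le\E\sup_{q(v)\le1}|\p_vF|^2 .
\end{equation}
Functions which are Lipschitz for $q^{1/2}$ have Gaussian tails, and the mean of $q(X-\operatorname{argmin}E)$ is at most the dimension. A marginal potential $V(x)=-\log\int e^{-E(x,y)}dy$ satisfies
\begin{equation}\label{eq:marg}
\p_u\p_vV=\E[\p_u\p_vE\mid x]-\cov(\p_uE,\p_vE\mid x),\qquad \p_u^2V\ge\min_w q(u,w).
\end{equation}

\emph{Weighted convexity.} Let $E$ be defined on $\cT_0$ and have bounded Hessian $T$. Suppose that for every $(1/L)$-Lipschitz $\omega:\La\to\R$, the symmetric part of $e^\omega Te^{-\omega}$ is everywhere at least $a>0$. Then
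\begin{equation}\label{eq:decay}
|\cov(F,G)|\le a^{-1}\sum_{y,z}e^{-|y-z|/L}\sup|\p_yF|\,\sup|\p_zG|.
\end{equation}
Indeed, let $X_t$ be the stationary Langevin diffusion. Its derivative $J_t$ in the initial point solves $\dot J=-T(X_t)J$, so $\|e^\omega J_te^{-\omega}\|\le e^{-at}$. Now use $\cov(F,G)=\int_0^\infty\E[\,J_t\operatorname{grad}F(X_0)\cdot\operatorname{grad}G(X_t)]\,dt$.

\emph{Dobrushin's estimates}~\cite{Dob,Fol}. Suppose the conditional law of each $\varphi_y$ given the other variables has bounded variance, and is $c_{yz}$-Lipschitz in $\varphi_z$ for the Wasserstein distance $W_1$, where $\sum_zc_{yz}e^{|y-z|}\le\frac12$. Then \eqref{eq:decay} holds with $L=2$ and a constant prefactor. If a second measure has the same conditional laws except at one site $x$, where they differ by a bounded amount in $W_1$, then the two expectations of $F$ differ by at most $C\sum_ye^{-|x-y|/2}\sup|\p_yF|$.

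\emph{The Landau--Kolmogorov inequality.} If a function on $\R^d$ is bounded by $a$ and its derivatives of order $30$ are bounded by $M\ge a$, then its derivatives of order at most $3$ are bounded by $C_d\,a^{0.9}M^{0.1}$.

\section{The real-valued model}\label{sec:real}

Let $f^0\in\cT_0$ be given by $f^0_x=\rho(x/N)/N$. For $w:\p\to\Z^m$ and $f\in\cT_0$ put
\[
Z(w,f)=\sum_{h=b_N+w\text{ on }\p}\exp\big(-H(h)+(f^0+f)\cdot h\big),
\]
where the sum is over the values of $h$ on $\La$. The real-valued model has a field $\varphi:\La\cup\p\to\R^m$ and auxiliary fields $\xi=(\xi_0,\dots,\xi_n)\in\cT_0^{n+1}$. Call a direction $U=(u,\zeta)$ in these variables \emph{allowed} if $u$ is constant on each $N\Gamma_i$. When $\Omega$ is the unit square, all directions are allowed. Set
\[
\|U\|^2=D(u)+|\zeta|^2,\qquad[U](x)=\sum_z\br{x-z}^{-20}\big(|\nabla u(z)|+|\zeta(z)|\big).
\]

\begin{proposition}\label{prop:real}
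There is $\beta_0(\lambda,m)>0$ such that for $\beta\le\beta_0$ and large $N$ there are $n\le\log N$ and a $C^3$ function $\cH(\varphi,\xi)$ with the following properties. The constants $c,C>0$ do not depend on $N$.
\begin{enumerate}
\item[(a)] For allowed $U$ we have $c\|U\|^2\le\p_U^2\cH\le C\|U\|^2$ everywhere, and $|\p_U\cH(b_N,0)|\le CN\|U\|$.
\item[(b)] For $r=2,3$ and allowed $U_i$ we have $|\p_{U_1}\cdots\p_{U_r}\cH|\le C\sum_x\prod_i[U_i](x)$.
\item[(c)] For $w:\p\to\R^m$ let $\widetilde Z(w,f)$ be the integral of $\exp(-\cH+(f^0+f)\cdot\varphi)$ over $\xi$ and over $\varphi$ equal to $b_N+w$ on $\p$. If $w$ is integer-valued and constant on each $N\Gamma_i$, then
\[
|\log Z(w,f)-\log\widetilde Z(w,f)|\le C\big(N^{-1}+\|\nabla f\|_1+e^{-N^{1/4}}\|w\|_\infty\big).
\]
For general integer-valued $w$ the same holds with $CN^{3/2}$ added on the right.
\end{enumerate}
\end{proposition}

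For the rest of this section we multiply all heights by $\e=\sqrt\beta$. They then lie in $\e\Z^m$, and $\lambda\le\Hess W\le1$. Until Section~\ref{sec:realproof}, the constants $C$, including those in exponents, depend only on $m$. We choose in turn a small $s_0$ and a large $K$ depending on $m$, a large $\ell_0$ depending also on $\lambda$, and finally a small $\e$. The scales are
\[
\ell_{n+1}=\ell_n^{3/2},\qquad s_n=\ell_n^2\ \ (n\ge1),\qquad L_n=\ell_n^{1/20}\sqrt{s_n},\qquad\tau_n=s_0+\dots+s_n\le2\ell_n^2.
\]

\subsection{Local functions}
We consider functions $F(\varphi,b)$ of interior values $\varphi\in(\R^m)^\La$ and real boundary values $b\in(\R^m)^\p$. Call $F$ \emph{invariant} if $F(\varphi+t,b+t)=F(\varphi,b)$ for all $t\in\R^m$, and \emph{periodic} if this holds for $t\in\e\Z^m$. For periodic $F$, let $\overline F$ be the average of $F(\varphi+t,b+t)$ over a period. It is invariant. With $\gamma_s$ the centered Gaussian density on $(\R^m)^\La$ of variance $s$ in each coordinate, put
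\[
F^{*s}(\psi,b)=-\log\int e^{-F(\varphi,b)}\gamma_s(\psi-\varphi)\,d\varphi .
\]
Let $\E_F$ denote expectation under the probability measure proportional to the integrand.

For a list $\alpha$ of at most three sites let $r(x,\alpha)=\max_{z\in\alpha}|x-z|$, with $r(x,\emptyset)=0$. Define
\[
\|F\|_{x,L}=\sup_{\alpha,\varphi,b}e^{r(x,\alpha)/L}|\p^\alpha F|,
\]
where all sites of $\alpha$ lie in $\La$. Define $\|F\|^\p_{x,L}$ in the same way, using lists with exactly one entry in $\p$.

The first lemma lets us estimate size and decay separately.

\begin{lemma}\label{lem:interp}
Let $G=F^+-F^-$, $x\in\La$ and $M,L\ge1$. Suppose that $|G|\le a\le1$ and that
\begin{enumerate}
\item[(1)] for each $r\ge2$, the $r$th derivatives of $F^\pm$ are bounded by $C_r$ if all indices lie in $\La$, and by $C_rM$ if exactly one lies in $\p$;
\item[(2)] $|\p_zG|\le Me^{-|x-z|/L}$ and $|\p_y\p_zF^\pm|\le Me^{-|y-z|/L}$ for $y\in\La$ and $z\in\La\cup\p$.
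\end{enumerate}
Then $\|G\|_{x,CL}\le Ca^{0.89}M^{0.01}$ and $\|G\|^\p_{x,CL}\le CM$.
\end{lemma}
\begin{proof}
Let $\alpha$ be nonempty. Let $z$ be its entry in $\p$ if there is one, and any entry otherwise. Then $\p^\alpha G$ is a derivative in interior variables of $\p_zG$, and also of $\p_y\p_zG$ for every other entry $y$. Apply the Landau--Kolmogorov inequality to these functions. Since $r(x,\alpha)\le|x-z|+\max_y|y-z|$, we get $|\p^\alpha G|\le CMe^{-r(x,\alpha)/3L}$. If $\alpha\subset\La$, the same inequality applied to $G$ gives $|\p^\alpha G|\le Ca^{0.9}$. Take the geometric mean of the two bounds with weights $0.01$ and $0.99$.
\end{proof}

The second says that an invariant local function depends only on nearby gradients.

\begin{lemma}\label{lem:grad}
Let $F$ be invariant, with $\|F\|_{x,L_n}\le\ell_n^{-K/2}$ and $\|F\|^\p_{x,L_n}\le\ell_n^K$. Let $1\le r\le3$, let $u_1,\dots,u_r$ be allowed, and put $v_i=(u_i-u_i(y_x))\mathbf 1_\La$. Then
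\[
|\p_{v_1}\cdots\p_{v_r}F|\le\ell_n^{-K/4}\prod_{i=1}^r\sum_z\br{x-z}^{-20}|\nabla u_i(z)|.
\]
\end{lemma}
\begin{proof}
Drop the index $n$. Write $v_i=(u_i-u_i(x))\mathbf 1_\La+(u_i(x)-u_i(y_x))\mathbf 1_\La$ and expand. By invariance, the derivative along a constant on $\La$ is minus the derivative along the same constant on $\p$, and all sites of $\p$ are at distance at least $d(x)$ from $x$. A term containing a constant direction can thus be bounded in two ways: by $\|F\|_{x,L}$, or by $\|F\|^\p_{x,L}$ with an extra factor decaying in $d(x)$. Take the geometric mean with weights $0.9$ and $0.1$. Every term is then at most $CL^6\ell^{-0.35K}$ times a product of $r$ factors of the form
\[
\sum_{z\in\La}e^{-|x-z|/60L}|u_i(z)-u_i(x)|\qquad\text{or}\qquad e^{-d(x)/60L}|u_i(x)-u_i(y_x)|.
\]
Write the differences as sums of gradients along geodesics, which is possible because $u_i$ is allowed. Each factor is at most $CL^C\sum_z\br{x-z}^{-20}|\nabla u_i(z)|$. The claim follows for large $K$.
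\end{proof}

\subsection{Induction on scales}
\begin{proposition}\label{prop:ind}
There are functions $Y_{n,x}$ and $P_{n,x}$, for $n\ge0$ and $x\in\La$, such that with
\[
A_{-1}=H-f^0\cdot\varphi,\qquad A_n=A_{n-1}^{*s_n}+\sum_xY_{n,x},
\]
the following hold.
\begin{enumerate}
\item[(i)] $Y_{n,x}$ is invariant, $\|Y_{n,x}\|_{x,L_n}\le\ell_n^{-K/2}$ and $\|Y_{n,x}\|^\p_{x,L_n}\le\ell_n^K$.
\item[(ii)] $P_{n,x}$ is periodic, $\overline{P_{n,x}}=0$, $\|P_{n,x}\|_{x,L_n}\le\ell_n^{-K}$ and $\|P_{n,x}\|^\p_{x,L_n}\le\ell_n^K$.
\item[(iii)] $|\p_y\p_zA_n|\le\ell_n^Ke^{-|y-z|/L_n}$ for $y\in\La$ and $z\in\La\cup\p$.
\item[(iv)] If $b$ takes values in $\e\Z^m$, then for all $\psi$
\[
\e^{m|\La|}\sum_{h\in(\e\Z^m)^\La}e^{-A_{-1}(h,b)}\gamma_{\tau_n}(\psi-h)=\exp\Big(-A_n(\psi,b)-\sum_xP_{n,x}(\psi,b)\Big).
\]
\end{enumerate}
\end{proposition}

We first record consequences of (i) up to level $n$. Fix $b$. For $\varphi$ defined on $\La\cup\p$, put $\psi_j=\varphi+\sum_{i\le j}\sqrt{s_i}\,\xi_i$ on $\La$, and
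\begin{equation}\label{eq:Hn}
\cH_n(\varphi,\xi)=H(\varphi)+\tfrac12|\xi|^2+\cY,\qquad\cY=\sum_{j\le n}\sum_xY_{j,x}\big(\psi_j-(\varphi-b)(y_x),\,b\big).
\end{equation}
By Lemma~\ref{lem:grad} and $\tau_j\le2\ell_j^2$, for allowed $U_i$ and $1\le r\le3$,
\begin{equation}\label{eq:Ysmall}
|\p_{U_1}\cdots\p_{U_r}\cY|\le C\sum_j\ell_j^{3-K/4}\sum_{x\in\La}\prod_i[U_i](x)\le\ell_0^{-1}\sum_{x\in\La}\prod_i[U_i](x).
\end{equation}
Hence $\frac\lambda2\|U\|^2\le\p_U^2\cH_n\le2\|U\|^2$ if $\ell_0$ is large. Unwinding the recursion, $e^{-A_n(\cdot,b)}$ is proportional to the density of $\psi_n$ under $\exp(-\cH_n+f^0\cdot\varphi)$, with $\varphi=b$ on $\p$. So \eqref{eq:marg} gives $0\le\p_u^2A_n\le2D(u)$ for $u\in\cT_0$. Also $\Hess F^{*s}\le1/s$ for any $F$, and the Hessian of $\sum_xY_{n,x}$ has norm at most $CL_n^4\ell_n^{-K/2}$. Therefore
\begin{equation}\label{eq:An}
0\le\p_u^2A_n\le2\min\big(D(u),\,|u|^2/s_n\big),\qquad u\in\cT_0.
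\end{equation}
Finally, $A_n(\varphi+t,b+t)-A_n(\varphi,b)$ depends only on $t$. Thus
\begin{equation}\label{eq:ward}
\sum_{z\in\La\cup\p}\p_y\p_zA_n=0,\qquad y\in\La.
\end{equation}

The next lemma is the step that requires two dimensions.

\begin{lemma}\label{lem:damp}
Assume (i)--(iii) up to level $n$, and let $s=s_{n+1}$. If $d(x)>\ell_{n+1}$, then $|\E_{A_n}P_{n,x}|\le\ell_n^{-2K}$ for all $\psi$ and $b$.
\end{lemma}
\begin{proof}
Write $\ell=\ell_n$ and $R=L_n\log^2\ell\le\ell^{1.1}$. Let $r_j=4^jR$ for $1\le j\le J$, where $J$ is maximal with $2r_J\le\ell^{3/2}$. Then $J\ge\frac14\log\ell$. Choose scalar functions $\chi_j$, equal to $1$ within distance $r_j$ of $x$ and to $0$ beyond distance $2r_j$, with
\[
|\chi_j|\le C,\qquad|\nabla\chi_j|\le C/r_j,\qquad\sum_z\chi_j(z)=0.
\]
They are supported in $\La$. For $i<j$ we have $\chi_j=1$ within distance $R$ of the support of $\chi_i$. In particular the $\chi_j$ are orthogonal.

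Condition on the class of $\varphi$ modulo the functions $\sum_jt_j\chi_j$, where $t_j\in\R^m$. Write $\varphi=\varphi^0+\sum_jt_j\chi_j$, where $\varphi^0$ minimizes $A_n+|\varphi-\psi|^2/2s$ in this class. The vector $t$ has density proportional to $e^{-E(t)}$, where $E$ and its gradient vanish at $0$ and $\Hess E\ge1/s$.

Since $D(\chi_j)\le C$ and $|\chi_j|^2\le Cs$, the diagonal blocks of $\Hess E$ are bounded by $C$, by \eqref{eq:An}. In a block with $i<j$, the term $|\varphi-\psi|^2$ contributes nothing, by orthogonality. In the contribution of $A_n$ we may replace $\chi_j$ by $\chi_j-1$, by \eqref{eq:ward}. So (iii) bounds these blocks by $\eta=\exp(-\frac12\log^2\ell)$.

Let $E_j(t_j)$ be the restriction of $E$ to the $j$th coordinate space. Then $|E-\sum_jE_j|\le J\eta|t|^2$. Under the laws proportional to $e^{-E}$ and to $\prod_je^{-E_j}$, the mean of $|t|^2$ is at most $mJs$. These two laws are therefore within $CJ^2s\eta$ in total variation.

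Put $T=\sum_jt_j$. The function $\sum_jt_j\chi_j$ equals $T$ within distance $R$ of $x$. So (ii) gives
\[
|P_{n,x}(\varphi,b)-\pi(T)|\le\eta\sum_j|t_j|,\qquad\text{where }\pi(T)=P_{n,x}(\varphi^0+T,b+T).
\]
The function $\pi$ is $\e\Z^m$-periodic, has mean zero and is bounded by $1$. It remains to bound its expectation under the product law.

The density $p_j\propto e^{-E_j}$ satisfies $(\int|\operatorname{grad}p_j|)^2\le\int|\operatorname{grad}E_j|^2p_j=\int(\Delta E_j)p_j\le C$. Its Fourier transform at $2\pi a/\e$ is thus at most $C\e/|a|$ in absolute value. Consequently
\[
|\E\,\pi(T)|\le\sum_{a\in\Z^m\setminus0}(C\e/|a|)^J\le\ell^{-3K},
\]
provided that $\e$ is small in terms of $K$. The other errors decay faster than any power of $\ell$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:ind}]
Fix a total order on $\La$.

\textbf{Step 1. The case $n=0$.} Let $F_x^-(\psi,b)$ be defined like $A_{-1}^{*s_0}$, except that for $y<x$ the integral over $\varphi_y$ is replaced by $\e^m$ times the sum over $\e\Z^m$. Define $F_x^+$ in the same way with $y\le x$, and put $G_x=F_x^+-F_x^-$. Each $G_x$ is periodic, and the left side of (iv) equals $\exp(-A_{-1}^{*s_0}-\sum_xG_x)$.

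Consider any of the corresponding measures. The conditional law of $\varphi_y$ is proportional to $e^{-v}$, on $\R^m$ or on $\e\Z^m$, where $1/s_0\le\Hess v\le2/s_0$. If $\e^2\le s_0$, its second moment about the minimizer of $v$ is at most $Cs_0$. The derivative of the conditional mean of a $1$-Lipschitz function $F$ in a neighboring value $\varphi_z$ is $-\cov(F,\p_zv)=O(s_0)$. Hence Dobrushin's estimates apply when $s_0$ is small.

In particular $\var\varphi_y\le C$ for all $\psi$. A linear tilt amounts to a change of $\psi$, so $\varphi_y$ has Gaussian tails about its mean. The first derivatives of $F_x^\pm$ are the expectations of the local Lipschitz functions $(\psi_y-\varphi_y)/s_0$ for $y\in\La$ and $\p_zH$ for $z\in\p$. The higher derivatives in Lemma~\ref{lem:interp} are joint cumulants of these functions, up to sign and a diagonal term $1/s_0$. Thus (1) and (2) of that lemma hold with $M=C$ and $L=2$.

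Moreover, $e^{-G_x}$ is an average of ratios of a Riemann sum of $e^{-v}$ to its integral, so $|G_x|\le C\e$. The lemma gives $\|G_x\|_{x,C}\le C\e^{0.89}$ and $\|G_x\|^\p_{x,C}\le C$. The choice $Y_{0,x}=\overline{G_x}$ and $P_{0,x}=G_x-\overline{G_x}$ satisfies (i)--(iv) for small $\e$.

\textbf{Step 2. Decay of correlations.} Assume the statement up to level $n$. Write $\ell,L,A,P_x$ for the objects at level $n$, and put $s=s_{n+1}=\ell^3$ and $R=L\log^2\ell$. Let $B=A+\sum_xt_xP_x$ with $t_x\in[0,1]$, and let $T$ be its Hessian in $\varphi$. By (ii), (iii) and \eqref{eq:An},
\begin{equation}\label{eq:B}
-\frac1{2s}\le T\le\frac3{s_n},\qquad|\p_y\p_zB|\le\ell^{K+C}e^{-|y-z|/2L}\quad(y\in\La,\ z\in\La\cup\p).
\end{equation}
Let $L'=C_1R\sqrt{s/s_n}$ and let $\omega$ be $(1/L')$-Lipschitz. The symmetric part of $e^\omega Te^{-\omega}-T$ has kernel
\[
T(y,z)\big(\cosh(\omega(y)-\omega(z))-1\big).
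\]
Partition $\Z^2$ into squares of side $\lceil R\rceil$. On a pair of equal or touching squares, subtract a constant from $\omega$ so that $|\omega|\le CR/L'$, and expand in powers of $\omega(y)$ and $\omega(z)$. This bounds the norm of the block by $C\|T\|(R/L')^2$. The remaining blocks have total norm at most $\ell^{K+C}e^{-R/8L}$, by \eqref{eq:B} and the Schur test.

For a large constant $C_1$ the total is at most $1/4s$. The measure $\E_B$ has Hessian $T+1/s\ge1/2s$. So it satisfies \eqref{eq:decay} with $a=1/4s$ and decay length $L'$. Note that $L'/L_{n+1}=C_1\ell^{-1/40}\log^2\ell$ is as small as we wish.

\textbf{Step 3. The new local terms.} Let $B_x=A+\sum_{x'<x}P_{x'}$, and set
\[
F_x^-=B_x^{*s},\qquad F_x^+=(B_x+P_x)^{*s},\qquad G_x=F_x^+-F_x^-=-\log\E_{B_x}e^{-P_x}.
\]
Each $G_x$ is periodic, $|G_x|\le\ell^{-K}$, and
\begin{equation}\label{eq:tele}
\Big(A+\sum_xP_x\Big)^{*s}=A^{*s}+\sum_xG_x.
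\end{equation}
The first derivatives of $B^{*s}$ are the expectations of $O_z=(\psi_z-\varphi_z)/s$ for $z\in\La$ and $O_z=\p_zB$ for $z\in\p$. As in Step 1, the higher derivatives with at most one index in $\p$ are given by joint cumulants of the $O_z$. With $B=B_x$ we also have
\[
\p_zG_x=\frac{\cov_{B}(O_z,e^{-P_x})}{\E_{B}\,e^{-P_x}}+\mathbf 1_{z\in\p}\,\E_{B+P_x}\p_zP_x.
\]
Gaussian concentration, \eqref{eq:B} and Step 2 now give (1) and (2) of Lemma~\ref{lem:interp}, with $M=\ell^{K+C}$ and decay length $CL'$. They also give the second bound in (2) for $A^{*s}$. Hence
\begin{equation}\label{eq:Gall}
\|G_x\|_{x,CL'}\le\ell^{-0.88K+C},\qquad\|G_x\|^\p_{x,CL'}\le\ell^{K+C}.
\end{equation}

Now suppose that $d(x)>\ell_{n+1}$. We have $G_x=\E_{B_x}P_x+O(\ell^{-2K})$. By Step 2 and (ii),
\[
\E_{B_x}P_x-\E_AP_x=-\int_0^1\cov_{A+t(B_x-A)}(P_x,B_x-A)\,dt=O(\ell^{-2K+C}).
\]
Lemma~\ref{lem:damp} then gives $|G_x|\le\ell^{-2K+C}$, and Lemma~\ref{lem:interp} improves \eqref{eq:Gall} to
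\begin{equation}\label{eq:Gfar}
\|G_x\|_{x,CL'}\le\ell^{-1.77K+C}.
\end{equation}

\textbf{Step 4. Closing the induction.} If $d(x)>\ell_{n+1}$, put $Y_{n+1,x}=\overline{G_x}$ and $P_{n+1,x}=G_x-\overline{G_x}$. Otherwise put
\[
Y_{n+1,x}(\varphi,b)=G_x\big(\varphi-b(y_x),\,b-b(y_x)\big),\qquad P_{n+1,x}=0.
\]
This function is invariant, and it equals $G_x$ when $b$ takes values in $\e\Z^m$. So (iv) follows from \eqref{eq:tele}. Its derivative in $b(y_x)$ is $-\sum_{z\ne y_x}\p_zG_x$. Since $|x-y_x|\le L_{n+1}$, this costs only a factor $\ell^C$ in $\|\cdot\|^\p_{x,L_{n+1}}$.

The required bounds are $\ell_{n+1}^{-K/2}=\ell^{-0.75K}$, $\ell_{n+1}^{-K}=\ell^{-1.5K}$ and $\ell_{n+1}^K=\ell^{1.5K}$. For large $K$, (i) and (ii) follow from \eqref{eq:Gall} and \eqref{eq:Gfar}. Property (iii) follows by summing the same bounds over $x$ and adding the bound for $A^{*s}$.
\end{proof}

\subsection{Proof of Proposition~\ref{prop:real}}\label{sec:realproof}
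Let $n$ be minimal with $\ell_n\ge N^{1/10}$. Then $L_n\le N^{1/6}$ and $\sum_x|P_{n,x}|\le N^{-1}$. Let $b=\e b_N$, and let $\cH$ be the function \eqref{eq:Hn} plus a normalizing constant. Parts (a) and (b) follow from \eqref{eq:Ysmall} and the assumptions on $W$ and $b_N$.

For (c), take (iv) with boundary values $b+w$, multiply by $e^{f\cdot\psi}$ and integrate over $\psi$. The left side becomes a constant times $Z(w,f)e^{\tau_n|f|^2/2}$. On the right, discard the $P_{n,x}$, unwind the recursion for $A_n$, and substitute $\xi_j+\sqrt{s_j}f$ for $\xi_j$. Up to a constant and a factor $e^{O(1/N)}$, this identifies $Z(w,f)$ with
\[
\int\exp\Big(-H(\varphi)+(f^0+f)\cdot\varphi-\tfrac12|\xi|^2-\sum_{j,x}Y_{j,x}(\psi_j+\tau_jf,\,b+w)\Big)\,d\varphi\,d\xi,
\]
where $\varphi=b+w$ on $\p$. By Lemma~\ref{lem:grad}, deleting the terms $\tau_jf$ changes the exponent by at most $C\|\nabla f\|_1$. By invariance and (i),
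\[
\big|Y_{j,x}(\psi_j,b+w)-Y_{j,x}(\psi_j-w(y_x),b)\big|\le\min\Big(2\ell_j^{-K/2},\ \ell_j^K\sum_{z\in\p}e^{-|x-z|/L_j}|w(z)-w(y_x)|\Big).
\]
If $w$ is constant on each $N\Gamma_i$, only sites with $|x-z|\ge cN$ contribute to the last sum. For general $w$, use the first bound for the $O(N^{3/2})$ sites with $d(x)\le\sqrt N$, and the second for the others. Summing over $j$ and $x$ and returning to the original units proves (c).\qed

\section{Asymptotics of variances}\label{sec:asym}

We now restrict $\varphi$ to an affine space $b_N+\cT$, where $\cT=\cB\oplus\cT_0$ and $\cB$ is one of the following.
\begin{itemize}
\item For the conditioned model, $\cB=0$.
\item For the unrestricted model, $\cB=\{\sum_ik_i\chi_i(\cdot/N):k\in\R^{m\nu}\}$, where $\chi_i$ is a fixed smooth function equal to $1$ near $\Gamma_i$ and to $0$ near the other $\Gamma_j$.
\item For the unit square, we may also take the space of linear maps $x\mapsto px$.
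\end{itemize}
In each case, the Cauchy--Schwarz inequality along rows and columns shows that $D$ is positive definite on $\cT$ and that
\begin{equation}\label{eq:cB}
\|\nabla v\|_\infty\le CN^{-1}D(v+w)^{1/2},\qquad v\in\cB,\ w\in\cT_0.
\end{equation}
Call a linear functional $f$ on $\cT$ \emph{normalized} if $f(v)^2\le CD(v)$ and the coefficients of its restriction to $\cT_0$ are bounded by $CN^{-2}$. The coefficient vector $f_\La\in\cT_0$ then satisfies $|f_\La|\le C/N$. We write $f(\varphi)$ for $f(\varphi-b_N)$.

\begin{proposition}\label{prop:equi}
Let $f,f'$ be normalized and let $l$ be any linear functional on $\cT$. Let $\var_t$ denote the variance under the measure proportional to $\exp(-\cH+l(\varphi)+tNf'(\varphi))$. Then
\[
\lim_{\delta\to0}\ \limsup_{N\to\infty}\ \sup_{|t|\le\delta}\big|\var_tf(\varphi)-\var_0f(\varphi)\big|=0,
\]
uniformly in $l$, $f$ and $f'$.
\end{proposition}

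Only the bounds on second and third derivatives in Proposition~\ref{prop:real} will be used, so we absorb $l$ into $\cH$.

\subsection{Smoothed potentials}
For $\tau\ge1$ let $\psi^\tau$ be the sum of $\varphi$ and an independent standard Brownian motion in $\cT_0$ at time $\tau$. Let $e^{-V_\tau}$ be its density on $b_N+\cT$. By \eqref{eq:marg},
\begin{equation}\label{eq:V}
cD_\tau(v)\le\p_v^2V_\tau\le CD(v),\qquad D_\tau(v):=\min_{w\in\cT_0}\big(D(v+w)+|w|^2/\tau\big)\ge\frac c\tau D(v).
\end{equation}
Here $c$ and $C$ do not depend on $\tau$. Constants which may depend on $\tau$, but not on $N$, are written $c_\tau$ and $C_\tau$. Put $\{v\}(x)=\sum_z\br{x-z}^{-3}|\nabla v(z)|$, so that $\|\{v\}\|_r\le C\|\nabla v\|_r$ for $1\le r\le\infty$.

\begin{lemma}\label{lem:tri}
For $u,v,w\in\cT$,
\[
|\p_u\p_vV_\tau|\le C_\tau\sum_x\{u\}\{v\},\qquad|\p_u\p_v\p_wV_\tau|\le C_\tau\sum_x\{u\}\{v\}\{w\}.
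\]
\end{lemma}
\begin{proof}
Given $\psi^\tau=\psi$, the vector $X=(\varphi-\psi,\xi)$ is indexed by the sites of $\La$ and has potential $\cH((\psi,0)+X)+|\varphi-\psi|^2/2\tau$. By Proposition~\ref{prop:real}, its Hessian $T$ satisfies $T\ge c_\tau$ and $\|T(y,z)\|\le C\br{y-z}^{-20}$.

For the weight $\omega(y)=(1+|y-z_0|/R)^{15}$, the Schur test gives $\|\omega T\omega^{-1}-T\|\le C/R$. This is at most $c_\tau/2$ for a suitable $R=R(\tau)$. So the propagator of any equation $\dot J=-T(t)J$ over a time $t$ has blocks bounded by $C_\tau e^{-c_\tau t/2}\br{y-z}^{-15}$.

Let $X_t$ be the Langevin diffusion for this potential started at $0$, and differentiate it in $\psi$. The derivative $\p_vX_t$ solves the linearized equation with a source bounded at site $x$ by $C\{v\}(x)$. Since $\{v\}(y)\le\br{x-y}^3\{v\}(x)$, we get $|\p_vX_t(x)|\le C_\tau\{v\}(x)$. In turn $\p_w\p_vX_t$ solves the same equation with a source bounded by $C_\tau\{v\}\{w\}$. Therefore $|\p_w\p_vX_t|\le C_\tau\{v\}\{w\}$.

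Finally, $\p_uV_\tau(\psi)=\lim_{t\to\infty}\E\,\p_{(u,0)}\cH((\psi,0)+X_t)$. By Proposition~\ref{prop:real}(b), the first two derivatives in $\psi$ of this expectation satisfy the claimed bounds uniformly in $t$. The corresponding bounds on difference quotients pass to the limit.
\end{proof}

Define
\[
Q_\tau(u,v)=\E\,\p_u\p_vV_\tau(\psi^\tau),\qquad M_\tau=\max_{u\in\cT}\big(2f(u)-Q_\tau(u,u)\big).
\]
Integration by parts shows that $\p_uV_\tau(\psi^\tau)$ has mean zero, variance $Q_\tau(u,u)$, and covariance $f(u)$ with $f(\psi^\tau)$. Hence
\begin{equation}\label{eq:CR}
M_\tau\le\var f(\psi^\tau)=\var f(\varphi)+\tau|f_\La|^2\le C+C\tau N^{-2}.
\end{equation}
For $\tau'>\tau$ we have $\p_uV_{\tau'}(\psi^{\tau'})=\E[\p_uV_\tau(\psi^\tau)\mid\psi^{\tau'}]$. So $Q_\tau$ decreases and $M_\tau$ increases with $\tau$. The maximizer $u$ satisfies
\begin{equation}\label{eq:opt}
Q_\tau(u,\cdot)=f,\qquad Q_\tau(u,u)=M_\tau,\qquad D(u)\le C_\tau.
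\end{equation}

\subsection{Approximating the variance}
The next lemma says that if $M_\tau$ stays nearly constant over a long range of scales, then it is close to the variance.

\begin{lemma}\label{lem:window}
If $\tau'\ge2\tau$ and $N$ is large, then
\[
\big|(\var f(\varphi))^{1/2}-M_\tau^{1/2}\big|^2\le C\big(M_{\tau'}-M_\tau+C_\tau/\tau'+\tau'N^{-2}\big).
\]
\end{lemma}
\begin{proof}
Let $u$ be the maximizer for $M_\tau$. Put $X=\p_uV_\tau(\psi^\tau)$, $X'=\p_uV_{\tau'}(\psi^{\tau'})$ and $\Sigma=\var(X\mid\psi^{\tau'})$. Since $Q_{\tau'}(u,u)\ge2f(u)-M_{\tau'}$,
\[
\E\Sigma=Q_\tau(u,u)-Q_{\tau'}(u,u)\le M_{\tau'}-M_\tau.
\]
We will apply \eqref{eq:BL} to $X'-f(\psi^{\tau'})$. Let $R=\lceil\sqrt{\tau'}\rceil$, and let $\cT_R$ be spanned by $\cB$ and the piecewise bilinear functions of Lemma~\ref{lem:approx}(a). By that lemma and \eqref{eq:cB}, any $v$ with $D_{\tau'}(v)\le1$ can be written as
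\[
v=v_1+v_2,\qquad v_1\in\cT_R,\ \ D(v_1)\le C,\qquad v_2\in\cT_0,\ \ |v_2|^2\le C\tau'.
\]

For $v_2$ we differentiate the Gaussian kernel. This gives $\p_{v_2}X'=\cov(X,v_2\cdot\psi^\tau\mid\psi^{\tau'})/(\tau'-\tau)$. Since $V_\tau$ is convex, the conditional variance of $v_2\cdot\psi^\tau$ is at most $(\tau'-\tau)|v_2|^2$. Thus
\[
|\p_{v_2}X'-f(v_2)|^2\le C\Sigma+C\tau'N^{-2}.
\]

For $v_1$ we use \eqref{eq:marg}, which gives
\[
\p_{v_1}X'=\E[\p_u\p_{v_1}V_\tau\mid\psi^{\tau'}]-\cov(X,\p_{v_1}V_\tau\mid\psi^{\tau'}).
\]
The same identity with $v_1$ in place of $u$, together with \eqref{eq:V}, shows that $\var(\p_{v_1}V_\tau\mid\psi^{\tau'})\le CD(v_1)$. Therefore
\[
|\p_{v_1}X'-f(v_1)|^2\le C\Sigma+C\,\E[\Theta\mid\psi^{\tau'}],\qquad\Theta=\sup_{w\in\cT_R,\ D(w)\le1}|\p_u\p_wV_\tau(\psi^\tau)-f(w)|^2.
\]

Let $(w_i)$ be a $D$-orthonormal basis of $\cT_R$. Every $w\in\cT_R$ satisfies $\|\nabla w\|_\infty^2\le CD(w)/R^2$. Hence $\sum_i|\nabla w_i|^2\le C/R^2$ and $\sum_i\{w_i\}^2\le C/R^2$ pointwise. By \eqref{eq:opt}, \eqref{eq:BL} and Lemma~\ref{lem:tri},
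\[
\E\Theta=\sum_i\var\big(\p_u\p_{w_i}V_\tau(\psi^\tau)\big)\le C_\tau\sum_x\{u\}^2\sum_i\{w_i\}^2\le C_\tau/\tau'.
\]
So \eqref{eq:BL} and \eqref{eq:V} bound $\var(X'-f(\psi^{\tau'}))$ by the right side of the lemma. Since $\var X'\le M_\tau$ and $\var f(\varphi)\le\var f(\psi^{\tau'})$, this gives the upper bound on $\var f(\varphi)$. The lower bound is \eqref{eq:CR}.
\end{proof}

\subsection{Dependence on the weight}
All of the above applies, with the same constants, to the measure tilted by $tNf'$. Write $Q_\tau^t$ and $M_\tau(t)$ for the resulting quantities.

\begin{lemma}\label{lem:cont}
For fixed $\tau$, the functions $t\mapsto M_\tau(t)$ are equicontinuous, uniformly in $N$, $l$, $f$ and $f'$.
\end{lemma}
\begin{proof}
We first show that the maximum is nearly attained on functions with gradient of order $1/N$. Let $u=v+w$ be the maximizer, with $v\in\cB$ and $w\in\cT_0$. For $\kappa\ge1/N$ put $u_\kappa=v+w_\kappa$, with $w_\kappa$ from Lemma~\ref{lem:approx}(b), and let $z=u-u_\kappa\in\cT_0$. Then $\|\nabla u_\kappa\|_\infty\le C_\tau\kappa$ and $|f(z)|\le CN^{-1}\|\nabla z\|_1$. By \eqref{eq:opt} and Lemma~\ref{lem:tri}, the loss incurred by using $u_\kappa$ in place of $u$ is
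\[
Q^t_\tau(z,z)=f(z)-Q^t_\tau(u_\kappa,z)\le C_\tau\kappa\|\nabla z\|_1\le C_\tau\kappa\sum_x|\nabla w|\,\mathbf 1_{|\nabla w|>\kappa}.
\]
The sum of the right side over $\kappa=2^i/N$, $1\le i\le I$, is at most $C_\tau D(w)\le C_\tau$. So restricting the maximum to $\|\nabla u\|_\infty\le C_\tau2^I/N$ changes $M_\tau(t)$ by at most $C_\tau/I$, for every $t$.

Completing the square shows that $Q_\tau^t(u,u)$ is the mean of the untilted function $\p_u^2V_\tau$ under the measure proportional to $\exp(-V_\tau+tNf')$. For $u$ in the restricted class, \eqref{eq:BL} and Lemma~\ref{lem:tri} give
\[
\Big|\frac d{dt}Q^t_\tau(u,u)\Big|=N\big|\cov(\p_u^2V_\tau,f')\big|\le C_\tau N\|\{u\}^2\|_2\le C_\tau N\|\nabla u\|_\infty D(u)^{1/2}\le C_\tau4^I.
\]
Hence $|M_\tau(t)-M_\tau(t')|\le C_\tau(1/I+4^I|t-t'|)$ for every $I$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:equi}]
Fix $J$. Choose $\tau(0),\dots,\tau(J)$, independent of $N$, with $\tau(j+1)\ge2\tau(j)$ and $C_{\tau(j)}/\tau(j+1)\le1/J$. By monotonicity and \eqref{eq:CR}, for each large $N$ there is $j<J$ with $M_{\tau(j+1)}(0)-M_{\tau(j)}(0)\le C/J$.

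By Lemma~\ref{lem:cont} there is $\delta=\delta(J)$ such that each $M_{\tau(i)}(t)$ varies by at most $1/J$ on $|t|\le\delta$. Lemma~\ref{lem:window} then gives $|\var_tf(\varphi)-M_{\tau(j)}(0)|\le CJ^{-1/2}$ for all $|t|\le\delta$ and large $N$. Since $J$ is arbitrary, the proof is complete.
\end{proof}

\section{Limit shape and fluctuations}\label{sec:proofs}

\subsection{The free energy}
The following variational principle is of a standard kind, compare~\cite{CKP,She,KL}. We include a proof because these references treat different classes of models.

\begin{proposition}\label{prop:var}
The limit defining $\sigma$ exists, and in either model
\[
\lim_{N\to\infty}N^{-2}\log Z_N(\rho)=F(\rho):=\sup_{v\in\mathfrak b+\V}\Big(\int\rho\cdot v-\int_\Omega\sigma(\nabla v)\Big).
\]
\end{proposition}
\begin{proof}
\textbf{Step 1. Changing boundary values.} For a lattice square $Q$ of side $R$, let $Z_Q(h)$ be the sum of $e^{-H}$ over configurations on its interior with boundary values $h$. Let $D_Q$ be the corresponding Dirichlet energy. We have $c|p|^2-C\le W(p)\le C(1+|p|^2)$. Comparing with the single configuration $h$, and summing along rows, we see that $|\log Z_Q(h)|$ and the expected Dirichlet energy are at most $C(R^2+D_Q(h))$.

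Suppose $h'-h$ agrees on the boundary with a real-valued function $u$, and $D_Q(u)\le\Delta$. For $a$ uniform in $[0,1)^m$, the function $\fl{u+a}$ has the same boundary values and has expected energy at most $C(\Delta+R\sqrt\Delta)$. Add it to the configuration and use Jensen's inequality in both directions. This gives
\begin{equation}\label{eq:change}
|\log Z_Q(h')-\log Z_Q(h)|\le C\Delta^{1/4}\big(R^2+D_Q(h)+D_Q(h')+\Delta\big)^{3/4}.
\end{equation}
In particular a bounded change in the boundary values $\fl{px}$ costs $O(R^{7/4})$. Tiling a large square by squares of side $R$ and freezing the values on their sides, we conclude by subadditivity that $\sigma$ exists. By \eqref{eq:change} the convergence is locally uniform, and
\[
|\sigma(p)-\sigma(p')|\le C|p-p'|^{1/2}(1+|p|+|p'|)^{3/2}.
\]
So $\int_\Omega\sigma(\nabla v)$ is a continuous function of $v\in H^1$.

\textbf{Step 2. Sums over a grid.} Let $h_N$ be height functions with $D(h_N)=O(N^2)$, whose rescalings converge in $L^2(\Omega)$ to some $v\in H^1$. Fix small $\delta,\gamma>0$. Take a grid of mesh $R=\fl{\delta N}$ such that the energy of $h_N$ within distance $\gamma R$ of the grid lines is $O(\gamma N^2)$. Such a grid exists, by averaging over its translates. Let $Q$ range over its squares contained in $N\Omega$. We claim that
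\begin{equation}\label{eq:grid}
\lim_{\gamma\to0}\limsup_{\delta\to0}\limsup_{N\to\infty}\Big|N^{-2}\sum_Q\log Z_Q(h_N)+\int_\Omega\sigma(\nabla v)\Big|=0.
\end{equation}
Let $l_Q$ be the affine function with the same mean value and mean gradient on $Q$ as $Nv(\cdot/N)$. Let $p_\delta$ equal $\nabla l_Q$ on $Q/N$ and $0$ elsewhere, so that $p_\delta\to\nabla v$ in $L^2(\Omega)$ as $\delta\to0$.

Apply \eqref{eq:change} to $h_N$ and $\fl{l_Q}$. For $u$ take their difference, multiplied by a cutoff supported in the boundary layer of width $\gamma R$. By the Poincar\'e inequality,
\[
N^{-2}\sum_Q\Delta_Q\le C\gamma+C\gamma^{-2}\|\nabla v-p_\delta\|_{L^2(\Omega)}^2+o(1)\qquad(N\to\infty).
\]
H\"older's inequality and Step 1 now give \eqref{eq:grid}.

\textbf{Step 3. Lower bound.} By density we may take $v-\mathfrak b$ smooth and constant near each $\Gamma_i$. Put $h_N=b_N+\fl{N(v-\mathfrak b)(\cdot/N)}$. Keep in $Z_N(\rho)$ only the configurations which equal $h_N$ outside the interiors of the squares $Q$. The triangles not meeting these interiors cost $O(\delta N^2)$. By the Jensen and Poincar\'e inequalities, replacing $N\br{h,\rho}$ with $N\br{h_N,\rho}$ also costs $O(\delta N^2)$. Now apply \eqref{eq:grid}.

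\textbf{Step 4. Upper bound.} As in Step 1, $D(h)\le CN^2$ with probability at least $\frac12$. The rescalings of such $h$ are precompact in $L^2_{\mathrm{loc}}$, and their limit points lie in $\mathfrak b+\V$. So any subsequence has a further subsequence along which, for some $v\in\mathfrak b+\V$, the configurations within $o(1)$ of $v$ have probability $e^{-o(N^2)}$. At the cost of a factor $N^2$ we may assume that a single grid works in Step 2 for all of them.

For these configurations $N\br{h,\rho}=N^2\int\rho\cdot v+o(N^2)$. There are $e^{o(N^2)}$ possibilities for $k$ and for the values on the sides of the squares. Given these, the interiors contribute at most $\prod_QZ_Q(h)$. The $O(\delta N^2)$ remaining sites contribute at most $e^{C\delta N^2}$, by summing along rows. Apply \eqref{eq:grid} to the configuration which maximizes the product.
\end{proof}

\subsection{Limit shape}
\begin{proof}[Proof of Theorem~\ref{thm:shape}]
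First take $\Omega=(0,1)^2$, $b_N=0$ and $\rho=0$. Put $\sigma_N(p)=-N^{-2}\log\widetilde Z(w_p,0)$, where $w_p(x)=px$. By Proposition~\ref{prop:real}(a), \eqref{eq:marg} and \eqref{eq:cB}, we have $c\le\Hess\sigma_N\le C$.

If the boundary values are within $O(1)$ of $w_p$, then the mean of $\|(\varphi,\xi)\|^2$ is $O(N^2\log N)$, by Proposition~\ref{prop:real}(a) and Section~\ref{sec:tools}. Rounding $w_p$ on $\p$ is a perturbation of Dirichlet energy $O(N)$. By Jensen's inequality it changes $\log\widetilde Z$ by $o(N^2)$. So Proposition~\ref{prop:real}(c) gives $\sigma_N\to\sigma$, and $\sigma$ satisfies the same convexity bounds as $\sigma_N$.

By Laplace's method,
\[
G_N(a)=N^{-2}\log\int\exp\big(N^2(a\cdot p-\sigma_N(p))\big)\,dp
\]
converges to the Legendre transform $\sigma^*(a)$. Take $\cB$ to be the space of linear maps. Then $\Hess G_N(a)$ is the covariance matrix of $Np$ in the real-valued model tilted by $N^2a\cdot p$. The coordinates of $Np$ are normalized functionals. By Proposition~\ref{prop:equi} and polarization, the bounded functions $\Hess G_N$ are asymptotically equicontinuous. The Arzel\`a--Ascoli theorem shows that $\sigma^*$ is $C^2$. Its Hessian is bounded above and below, so $\sigma$ is $C^2$ as well.

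Return to a general domain. By uniform convexity the minimizer $\fh$ exists and is unique. We claim that
\begin{equation}\label{eq:F}
F(\rho+t\theta)=F(\rho)+t\int\theta\cdot\fh+\frac{t^2}2\cG(\theta)+o(t^2).
\end{equation}
Substitute $\fh+tv$ in the definition of $F$ and use the Euler--Lagrange equation for $\fh$. Then
\[
t^{-2}\Big(F(\rho+t\theta)-F(\rho)-t\int\theta\cdot\fh\Big)=\sup_{v\in\V}\Big(\int\theta\cdot v-\int_\Omega\sigma^t(x,\nabla v)\Big),
\]
where $\sigma^t(x,p)=t^{-2}\big(\sigma(\nabla\fh+tp)-\sigma(\nabla\fh)-t\,\sigma'(\nabla\fh)p\big)$. Let $v_\theta$ be the maximizer in the definition of $\cG(\theta)$. By dominated convergence, the value of the functional on the right at $v_\theta$ tends to $\frac12\cG(\theta)$, and its derivative at $v_\theta$ tends to $0$ in the dual of $\V$. The functional is uniformly concave, so \eqref{eq:F} follows.

Proposition~\ref{prop:var}, \eqref{eq:F} and the exponential Chebyshev inequality give the convergence in probability.
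\end{proof}

\subsection{Gaussian free field convergence for the conditioned model}
Consider either model, with the corresponding $\cB$. Let $\widetilde\E$ denote expectation under the measure proportional to $\exp(-\cH+N\br{\varphi,\rho})$, where $\varphi\in b_N+\cT$. In the unrestricted case $k$ is now a real random vector, and the part of $\br{\varphi,\rho}$ coming from the holes is an affine function of $k$.

By Proposition~\ref{prop:real}(a), the logarithm of the density of $k$ has Hessian between $-C$ and $-c$, and its maximum lies within $O(N\log N)$ of the origin. The same holds with $\rho+t\theta$ in place of $\rho$ in the linear term, for bounded $t$. Consequently the sum of this density over $\Z^{m\nu}$ is comparable to its integral. Moreover, the error $e^{-N^{1/4}}|k|$ in Proposition~\ref{prop:real}(c) changes the sum only by a factor $1+o(1)$.

\begin{lemma}\label{lem:clt}
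For every $\theta\in C_c^\infty(\R^2;\R^m)$ we have $\log\widetilde\E\exp\br{\varphi-\widetilde\E\varphi,\theta}\to\frac12\cG(\theta)$.
\end{lemma}
\begin{proof}
Put $\Psi_N(t)=N^{-2}\log\widetilde\E\exp(tN\br{\varphi,\theta})$. The vector $f=tN^{-1}\theta(\cdot/N)\mathbf 1_\La$ has $\|\nabla f\|_1=O(1)$. So Propositions~\ref{prop:real}(c) and~\ref{prop:var} give
\[
\Psi_N(t)\to F(\rho+t\theta)-F(\rho).
\]
The functional $\br{\cdot,\theta}$ is normalized, and $\Psi_N''(t)=\var_t\br{\varphi,\theta}$. By Proposition~\ref{prop:equi},
\[
\lim_{t\to0}\limsup_{N\to\infty}\big|t^{-2}\big(\Psi_N(t)+\Psi_N(-t)\big)-\Psi_N''(0)\big|=0.
\]
Comparing with \eqref{eq:F}, we get $\Psi_N''(0)\to\cG(\theta)$. The quantity in the lemma equals $\int_0^1(1-z)\Psi_N''(z/N)\,dz$. A second application of Proposition~\ref{prop:equi} finishes the proof.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:fixed}]
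The vector $f=N^{-2}\theta(\cdot/N)$ has $\|\nabla f\|_1=O(1/N)$. So Proposition~\ref{prop:real}(c) with $w=0$ gives $\E e^{\br{h,\theta}}=(1+o(1))\,\widetilde\E e^{\br{\varphi,\theta}}$. By Lemma~\ref{lem:clt}, the joint moment generating function of the $\br{h-\widetilde\E\varphi,\theta_j}$ converges everywhere to that of the $\Phi(\theta_j)$. This implies convergence in distribution. It also implies convergence of means, so the centering may be replaced by $\E h$.
\end{proof}

\subsection{Discrete Gaussians in the unrestricted model}
\begin{proof}[Proof of Theorem~\ref{thm:free}]
Let $\mu_N=\widetilde\E k$ and fix $\theta\in C_c^\infty(\Omega;\R^m)$. Define $\pi_N^\theta$ on $\R^{m\nu}$ by
\[
\pi_N^\theta(a)\,da=\widetilde\E\big[\exp\br{\varphi-\widetilde\E\varphi,\theta};\ k-\mu_N\in da\big].
\]
A test function supported inside a hole picks out a linear function of $k_i$, with convergent coefficients. So Lemma~\ref{lem:clt} and the remark after Definition~\ref{def:gff} show that the Laplace transform of $\pi_N^\theta$ converges to that of
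\[
\pi^\theta(a)=c_0\exp\Big(-\tfrac12\cD(g_a)+\int\theta\cdot g_a+\tfrac12\cG_0(\theta)\Big),
\]
where $c_0$ normalizes $\pi^0$.

In particular the total mass and the barycenter of $\pi_N^\theta$ converge. Also $-C\le\Hess\log\pi_N^\theta\le-c$. The functions $\pi_N^\theta$ are therefore equicontinuous and bounded by $Ce^{-c|a|^2}$. It follows that $\pi_N^\theta\to\pi^\theta$ uniformly.

Now use Proposition~\ref{prop:real}(c) for each integer value of $k$. Along the subsequence in the theorem, for $a\in\Z^{m\nu}$,
\[
\E\big[\exp\br{h-\widetilde\E\varphi,\theta};\ k-\fl{\mu_N}=a\big]\longrightarrow\frac{\pi^\theta(a-\mu)}{\sum_{a'\in\Z^{m\nu}}\pi^0(a'-\mu)}
=\PP(S=a)\exp\Big(\int\theta\cdot g_{a-\mu}+\tfrac12\cG_0(\theta)\Big).
\]
The left side is bounded by $Ce^{-c|a|^2}$. So the joint moment generating function of $(k-\fl{\mu_N},\,h-\widetilde\E\varphi)$ converges to that of $(S,\,\Phi+g_{S-\mu})$, with $S$ and $\Phi$ independent. The means converge too, and subtracting them proves the theorem.
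\end{proof}

\section{Matching with conjectures on height fluctuations}\label{sec:match}

In this section $m=1$.

\subsection{Kenyon--Okounkov conjecture}
The uniformly elliptic matrix field $\Hess\sigma(\nabla\fh)$ defines a conformal structure on $\Omega$. In an isothermal coordinate $\zeta$ for this structure, \eqref{eq:form} becomes
\begin{equation}\label{eq:iso}
\cD(v)=\int_{\zeta(\Omega)}\varkappa\,|\nabla v|^2,\qquad\varkappa=\sqrt{\det\Hess\sigma(\nabla\fh)}.
\end{equation}
For dimer models one has $\det\Hess\sigma=\pi^2$ at liquid slopes~\cite{KOS}, and $\zeta$ gives the complex structure of~\cite{KO}. The field defined by \eqref{eq:iso} is then $\pi^{-1/2}$ times the standard Gaussian free field in the coordinate $\zeta$. This is the limit predicted in~\cite{KO} and found on the cylinder in~\cite{ARV}. Theorem~\ref{thm:fixed} is the same statement with the dimer surface tension replaced by ours.

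In our setting $\det\Hess\sigma$ is typically not constant. Expanding $W$ to first order at $p$, and noting that the linear term telescopes, shows that $\sigma-W$ is bounded. By Theorem~\ref{thm:shape} and J\"orgens' theorem~\cite{Jor}, $\det\Hess\sigma$ is constant on $\R^2$ only if $\sigma$ is quadratic. So the determinant varies with the slope whenever $W$ is not within bounded distance of a quadratic polynomial. The fluctuations then depend on the function $\varkappa$ as well as on the conformal structure, as predicted for interacting models in~\cite{GBDJ}.

\subsection{Hole height fluctuations}
Suppose there is one hole, and let $g=g_1$ be the $\cD$-harmonic function equal to $0$ on the outer boundary and to $1$ on the hole. Theorem~\ref{thm:free} gives
\[
\PP(S=a)\propto e^{-C(a-\mu)^2},\qquad C=\frac12\int_{\zeta(\Omega)}\varkappa\,|\nabla g|^2.
\]
For $\varkappa=\pi$ this is the constant $\frac\pi2\int|\nabla g|^2$ of~\cite[Conjecture 24.1]{Gor}. On the cylinder of~\cite{ARV} it equals $\frac12|\log t|$, the parameter of the shift in the periodic Schur process. For several holes, Theorem~\ref{thm:free} gives the corresponding form of~\cite[Conjecture 24.2]{Gor}, together with the independence of the discrete and continuous components.

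\begin{thebibliography}{99}
\bibitem{AF} E.~Acerbi and N.~Fusco, An approximation lemma for $W^{1,p}$ functions, in \emph{Material Instabilities in Continuum Mechanics}, Oxford Univ. Press, 1988.
\bibitem{ARV} A.~Ahn, M.~Russkikh and R.~Van Peski, Lozenge tilings and the Gaussian free field on a cylinder, arXiv:2105.00551.
\bibitem{AD} S.~Armstrong and P.~Dario, Quantitative hydrodynamic limits of the Langevin dynamics for gradient interface models, arXiv:2203.14926.
\bibitem{AW} S.~Armstrong and W.~Wu, $C^2$ regularity of the surface tension for the $\nabla\phi$ interface model, arXiv:1909.13325.
\bibitem{BBD} R.~Bauerschmidt, T.~Bodineau and B.~Dagallier, Stochastic dynamics and the Polchinski equation: an introduction, \emph{Probab. Surv.} 21 (2024).
\bibitem{BPR} R.~Bauerschmidt, J.~Park and P.-F.~Rodriguez, The Discrete Gaussian model, I and II, arXiv:2202.02286 and arXiv:2202.02287.
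\bibitem{BN} T.~Berggren and M.~Nicoletti, Gaussian free field and discrete Gaussians in periodic dimer models, arXiv:2502.07241.
\bibitem{BGG} G.~Borot, V.~Gorin and A.~Guionnet, Macroscopic asymptotics in discrete beta-ensembles and random tilings, arXiv:2601.16377.
\bibitem{BL} H.~J.~Brascamp and E.~H.~Lieb, On extensions of the Brunn--Minkowski and Pr\'ekopa--Leindler theorems, \emph{J. Funct. Anal.} 22 (1976).
\bibitem{BuG} A.~Bufetov and V.~Gorin, Fourier transform on high-dimensional unitary groups with applications to random tilings, \emph{Duke Math. J.} 168 (2019).
\bibitem{CD} D.~Chelkak and Z.~Deiman, Domino tilings of black-and-white Temperleyan cylinders, arXiv:2601.13332.
\bibitem{CKP} H.~Cohn, R.~Kenyon and J.~Propp, A variational principle for domino tilings, \emph{J. Amer. Math. Soc.} 14 (2001).
\bibitem{Dob} R.~L.~Dobrushin, Prescribing a system of random variables by conditional distributions, \emph{Theory Probab. Appl.} 15 (1970).
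\bibitem{Fol} H.~F\"ollmer, A covariance estimate for Gibbs measures, \emph{J. Funct. Anal.} 46 (1982).
\bibitem{FS} J.~Fr\"ohlich and T.~Spencer, The Kosterlitz--Thouless transition in two-dimensional abelian spin systems and the Coulomb gas, \emph{Comm. Math. Phys.} 81 (1981).
\bibitem{GOS} G.~Giacomin, S.~Olla and H.~Spohn, Equilibrium fluctuations for $\nabla\varphi$ interface model, \emph{Ann. Probab.} 29 (2001).
\bibitem{Giu} A.~Giuliani, Scaling limits and universality of Ising and dimer models, arXiv:2110.09372.
\bibitem{GMT} A.~Giuliani, V.~Mastropietro and F.~L.~Toninelli, Non-integrable dimers: universal fluctuations of tilted height profiles, arXiv:1904.07526.
\bibitem{Gor} V.~Gorin, \emph{Lectures on Random Lozenge Tilings}, Cambridge Univ. Press, 2021.
\bibitem{GBDJ} E.~Granet, L.~Budzik, J.~Dubail and J.~L.~Jacobsen, Inhomogeneous Gaussian free field inside the interacting arctic curve, \emph{J. Stat. Mech.} (2019).
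\bibitem{Hua} J.~Huang, Height fluctuation for lozenge tilings of polygons, arXiv:2609.04789.
\bibitem{Jor} K.~J\"orgens, \"Uber die L\"osungen der Differentialgleichung $rt-s^2=1$, \emph{Math. Ann.} 127 (1954).
\bibitem{KO} R.~Kenyon and A.~Okounkov, Limit shapes and the complex Burgers equation, \emph{Acta Math.} 199 (2007).
\bibitem{KOS} R.~Kenyon, A.~Okounkov and S.~Sheffield, Dimers and amoebae, \emph{Ann. of Math.} 163 (2006).
\bibitem{KL} R.~Koteck\'y and S.~Luckhaus, Nonlinear elastic free energies and gradient Young--Gibbs measures, \emph{Comm. Math. Phys.} 326 (2014).
\bibitem{LL} B.~Laslier and E.~Lubetzky, Tilted Solid-On-Solid is liquid: scaling limit of SOS with a potential on a slope, preprint, 2024; and GFF for 3D Ising interfaces in three moves of Tetris, arXiv:2611.16943.
\bibitem{Mil} J.~Miller, Fluctuations for the Ginzburg--Landau $\nabla\phi$ interface model on a bounded domain, \emph{Comm. Math. Phys.} 308 (2011).
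\bibitem{NS} A.~Naddaf and T.~Spencer, On homogenization and scaling limit of some gradient perturbations of a massless free field, \emph{Comm. Math. Phys.} 183 (1997).
\bibitem{OA1} OpenAI, BKT universality for height and planar spin fields, preprint, github.com/openai/math, 2026.
\bibitem{OA2} OpenAI, Gaussian free-field limits of weighted integer Lipschitz heights, preprint, github.com/openai/math, 2026.
\bibitem{She} S.~Sheffield, Random surfaces, \emph{Ast\'erisque} 304 (2005).
\end{thebibliography}

\end{document}
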